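\documentclass[twoside,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\setlist[enumerate]{itemsep=1pt,topsep=4pt,parsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\M}{\mathcal M}
\newcommand{\bb}{\mathbf b}
\newcommand{\ee}{\mathbf e}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\tr}{^{\mathsf T}}

\begin{document}

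\title{A power saving in the growth rate of multicolor Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R_r(k)$ be the smallest $n$ for which no coloring of the edges of
$K_n$ with $r$ colors avoids a monochromatic $K_k$. We show that, for some
absolute constant $c>0$, every $r\ge2$, and all $k$ sufficiently large in
terms of $r$,
\[
 R_r(k)\le\frac{2}{r!}\frac{(r(k-1))!}{((k-1)!)^r}\exp(-ck\log r)
 \le r^{(r-c)k}.
\]
The best earlier bound, due to Yang and Mao, has $1/\log^2(2r)$ in place
of $\log r$.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Given $r,k\ge2$, the Ramsey number $R_r(k)$ is the smallest $n$ such that,
however the edges of $K_n$ are colored from $[r]=\{1,\ldots,r\}$, some $k$
vertices span edges of only one color. It exists by Ramsey's theorem
\cite{Ramsey}, and the argument of Erd\H{o}s and Szekeres \cite{ES} shows
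that
\[
 R_r(k)\le M_r(k):=\frac{(r(k-1))!}{((k-1)!)^r}\le r^{rk}.
\]
Logarithms are to base $e$. We write $x_+=\max\{x,0\}$ and $x_-=(-x)_+$.
Implicit constants are absolute unless we say otherwise.

When $r=2$, the first exponential improvement is due to Campos, Griffiths,
Morris, and Sahasrabudhe \cite{CGMS}. The base of the exponential was then
lowered to $3.8$ by Gupta, Ndiaye, Norin, and Wei \cite{GNNW}, and a recent
computer-assisted argument of Chen, Fan, and Wang gives $3.4451$
\cite{CFW}. For fixed $r$ and large $k$, the known lower bounds have the
form $2^{\Theta(rk)}$; see \cite{CP}.

For general $r$, Balister, Bollob\'as, Campos, Griffiths, Hurley, Morris,
Sahasrabudhe, and Tiba \cite{Balister} proved that there is $\delta_r>0$
with
\begin{equation}\label{eq:balister}
 R_r(k)\le r^{rk}e^{-\delta_rk}\qquad\text{for all sufficiently large }k.
\end{equation}
Their $\delta_r$ has order $r^{-12}$. Narang and Tang \cite{NT} raised it
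to order $r^{-9}\log^{-6}(2r)$. Jo \cite{Jo}, building on the first
version of \cite{YM}, reached order $r^{-1}\log^{-2}(2r)$. The strongest
previous result is that of Yang and Mao \cite{YM}: for an absolute $c>0$
and all $r,k\ge3$,
\begin{equation}\label{eq:YM}
 R_r(k)\le\frac2{r!}M_r(k)\exp\!\left(-\frac{ck}{\log^2(2r)}\right).
\end{equation}
In each of these bounds $\delta_r$ tends to zero, so the resulting estimate
for $\limsup_kR_r(k)^{1/k}$ is $(1-o(1))r^r$ as $r\to\infty$.

We obtain a saving that grows with the number of colors.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every
$r\ge2$ there is $k_0(r)$ such that, for all $k\ge k_0(r)$,
\[
 R_r(k)\le\frac2{r!}M_r(k)\exp(-ck\log r).
\]
\end{theorem}

It is deduced from an off-diagonal estimate. Here $R(k_1,\ldots,k_r)$ is the
Ramsey number in which color $i$ has target $K_{k_i}$.

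\begin{theorem}\label{thm:offdiag}
There are absolute constants $c_0,r_0>0$ such that the following holds for
$r\ge r_0$ and all $K$ sufficiently large in terms of $r$. If
$b_1,\ldots,b_r\in\{0,\ldots,K\}$ have sum $B$, then
\[
 R(b_1+1,\ldots,b_r+1)\le1+\frac{B!}{b_1!\cdots b_r!}
 \exp\!\left(-\frac{c_0\log r}{r}\Bigl(B-\frac{rK}2\Bigr)_+\right).
\]
\end{theorem}

\begin{corollary}\label{cor:rate}
For some absolute $c>0$ and every $r\ge2$,
\[
 \limsup_{k\to\infty}R_r(k)^{1/k}\le r^{r-c}.
\]
\end{corollary}

The exponent saved in Theorem~\ref{thm:main} exceeds that in \eqref{eq:YM}
by a factor of order $\log^3r$. The theorem has two limitations. First,
$k_0(r)$ comes from the regularity lemma and a compactness argument, and we
give no estimate for it. Below this threshold we do not improve
\eqref{eq:YM}. Second, one would like to save $e^{-crk}$, that is, to prove
$R_r(k)\le((1-c)r)^{rk}$. We do not achieve this. The example closing
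Section~\ref{sec:analytic} shows that the exponent in our correlation
inequality is already of the best possible order.

The method builds a monochromatic book whose spine has about $t$ vertices.
Up to $O(rt)$ vertices are drawn in turn from a reservoir of size
$\exp(\Theta(rk\log r))$, and repeated use of such books saves
$\exp(-\Omega(rt))$. Each draw needs many pairs of reservoir vertices on
which $r$ inner products $Z_1,\ldots,Z_r$ are all at least $-1$. In
\cite{YM} this shrinks the reservoir by $\exp(O(r\log^3r))$ per step. We
lose only $\exp(O(r))$, which allows $t$ of order $k(\log r)/r$.

To do so, we work with a reservoir and pages that maximize a suitable
score. Maximality gives an exponential tail bound for sums of the $Z_i$,
and it rules out large rectangles on which some $Z_i$ has a substantially
negative mean. We then observe that, on the cells of a regular partition,
the \emph{cumulants} of $(Z_1,\ldots,Z_r)$ are approximately inner products
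themselves. Together with the tail bound, this forces all cumulants of
order at least three to be small. The vector is therefore close to a
mixture of Gaussian vectors with bounded variances, and each of these lies
in a small box around its mean with probability $\exp(-O(r))$.

The reservoir with one page per color, the inner products $Z_i$, and the
positivity of their moments come from \cite{Balister}. The passage from
books to Ramsey numbers, including color-dependent spine targets and colors
without pages, is that of \cite{YM}. We phrase it as an induction, as in
\cite{GNNW,Jo}. Our use of maximality resembles the use of spread sets by
Kelley and Meka \cite{KM}.

Section~\ref{sec:prelim} collects tools. The correlation inequality and the
book lemma occupy Sections~\ref{sec:analytic} and~\ref{sec:book}, and
Section~\ref{sec:main} derives the results above.

\section{Preliminaries}\label{sec:prelim}

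In an $r$-edge-colored complete graph, $N_i(v)$ is the set of vertices
joined to $v$ in color $i$. For nonempty and possibly intersecting vertex
sets $X,Y$, put
\[
 p_i(X,Y)=\min_{x\in X}\frac{|N_i(x)\cap Y|}{|Y|}.
\]
A \emph{color-$i$ book} $(T,P)$ consists of a color-$i$ clique $T$, the
\emph{spine}, and a \emph{page} $P\subseteq\bigcap_{x\in T}N_i(x)$.

For a vector $\bb=(b_1,\ldots,b_r)$ of nonnegative integers, write
$B=\sum_ib_i$ and $\M(\bb)=B!/\prod_ib_i!$. The coordinate vectors are
$\ee_1,\ldots,\ee_r$. Call a vertex set $W$ \emph{$\bb$-bounded} if, for
each $i$, it contains no color-$i$ clique on $b_i+1$ vertices. The
Erd\H{o}s--Szekeres bound \cite{ES} says that such a set satisfies
\begin{equation}\label{eq:ES}
 |W|\le\M(\bb).
\end{equation}

\begin{lemma}\label{lem:multinomial}
Suppose that $1\le b_i\le K$ for all $i$, and put $w_i=b_i/B$. Then
$\M(\bb)\ge(B/(eK))^B$ and $\M(\bb-\ee_i)=w_i\M(\bb)$. If $w_i\le1/3$ and
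$4\le t\le b_i$, then
\[
 \M(\bb-t\ee_i)\le w_i^t\exp\!\left(-\frac{t^2}{4b_i}\right)\M(\bb).
\]
\end{lemma}

\begin{proof}
The first claim follows from $B!\ge(B/e)^B$ and $b_i!\le K^{b_i}$. For the
others, note that
\[
 \frac{\M(\bb-t\ee_i)}{\M(\bb)}=w_i^t\prod_{j=0}^{t-1}\frac{1-j/b_i}{1-j/B}.
\]
If $w_i\le1/3$, the logarithm of the $j$th factor is at most
$-j/b_i+j/B\le-2j/(3b_i)$. Sum over $j$ and use $t(t-1)/3\ge t^2/4$.
\end{proof}

A \emph{Gram kernel} on a finite set $X$ is a function
$Z(x,y)=\ip{\sigma(x)}{\sigma(y)}$, where $\sigma$ maps $X$ into a real or
complex Hilbert space. Taking tensor products shows that a product of Gram
kernels is a Gram kernel. For probability measures $\pi,\pi'$ on $X$,
\begin{equation}\label{eq:gram}
 \int Z\,d(\pi\otimes\pi')=\ip{\int\sigma\,d\pi}{\int\sigma\,d\pi'}.
\end{equation}
Thus averaging a Gram kernel produces a Gram kernel on any finite set of
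measures, and the average is nonnegative when $\pi=\pi'$. We regard a
kernel on $X$ as a random variable by evaluating it at a uniform element
of $X\times X$.

We use the usual multi-index notation, and $\ii=\sqrt{-1}$. Let $\nu$ be a
probability measure on $\R^r$ with finite moments
$\mu_\alpha(\nu)=\int z^\alpha\,d\nu$. Its \emph{cumulants}
$\kappa_\alpha(\nu)$ are the polynomials in the moments defined by the
identity of formal power series
\begin{equation}\label{eq:cumulants}
 \sum_\alpha\mu_\alpha(\nu)\frac{s^\alpha}{\alpha!}
 =\exp\Bigl(\sum_{\alpha\ne0}\kappa_\alpha(\nu)\frac{s^\alpha}{\alpha!}\Bigr).
\end{equation}
Those of order one form the mean, and those of order two form the
covariance matrix. The next identity is a two-index form of Good's formula
\cite{Good}.

\begin{lemma}\label{lem:good}
Let $q=|\alpha|\ge1$ and $\omega=e^{2\pi\ii/q}$. If $z_{ab}$, for
$a,b\in[q]$, are independent random vectors with law $\nu$, then
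\[
 \E\Bigl(\sum_{a,b}\omega^{a-b}z_{ab}\Bigr)^\alpha=q^2\kappa_\alpha(\nu).
\]
\end{lemma}

\begin{proof}
By independence, the formal moment generating function of the sum is
\[
 \exp\Bigl(\sum_{\beta\ne0}\kappa_\beta(\nu)\frac{s^\beta}{\beta!}
 \sum_{a,b}\omega^{(a-b)|\beta|}\Bigr).
\]
The inner sum is $0$ for $|\beta|<q$ and $q^2$ for $|\beta|=q$. Compare
coefficients of $s^\alpha$.
\end{proof}

Finally, we need a standard form of Szemer\'edi's regularity lemma
\cite{Szemeredi} and its counting lemma. For $f:X\times X\to[-1,1]$ and
nonempty $V,V'\subseteq X$, let $\bar f$ be the mean of $f$ on $V\times V'$.
The pair $(V,V')$ is \emph{$\varepsilon$-regular} for $f$ if
\[
 \Bigl|\sum_{x\in V_1,\,y\in V_1'}\bigl(f(x,y)-\bar f\bigr)\Bigr|
 \le\varepsilon|V||V'|\qquad(V_1\subseteq V,\ V_1'\subseteq V').
\]
Given a partition of $X$, a \emph{random cell} is the pair $(V,V')$ of parts
containing two independent uniform points of $X$.

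\begin{lemma}\label{lem:regularity}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For any $m$ functions $X\times X\to[-1,1]$ and any $\varepsilon>0$,
there is a partition of $X$, with a number of parts bounded in terms of $m$
and $\varepsilon$, whose random cell is $\varepsilon$-regular for all $m$
functions with probability at least $1-\varepsilon$.
\item Let $(V,V')$ be $\varepsilon$-regular for each of the functions
$f_{ab}$, where $a,b\in[q]$. For independent uniform $x_1,\ldots,x_q\in V$
and $y_1,\ldots,y_q\in V'$,
\[
 \Bigl|\E\prod_{a,b}f_{ab}(x_a,y_b)-\prod_{a,b}\bar f_{ab}\Bigr|
 \le4q^2\varepsilon.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), consider the sum of $\E\bar f^{\,2}$ over the $m$ functions, where
the expectation is over a random cell. It lies in $[0,m]$. If a partition
fails, refine it by one pair of witnesses $V_1,V_1'$ from each irregular
cell. This raises the sum by at least $\varepsilon^3$, so at most
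$m/\varepsilon^3$ refinements occur.

For (ii), replace the factors by their means one at a time. When all
variables except $x_a,y_b$ are fixed, the factors other than $f_{ab}$ form a
product $g(x_a)g'(y_b)$ with $|g|,|g'|\le1$. Each replacement therefore
costs at most $4\varepsilon$.
\end{proof}

\section{A correlation inequality}\label{sec:analytic}

\v{S}id\'ak's inequality \cite{Sidak} implies that a centered Gaussian
vector in $\R^r$ with bounded variances lies in a fixed cube with
probability $e^{-O(r)}$. We begin with a version that tolerates small
higher cumulants. The proof uses a band-limited minorant of the cube, in
the style of Beurling and Selberg.

\begin{lemma}\label{lem:box}
For every $v\ge1$ there are $\beta,\varepsilon\in(0,1)$ and $C\ge1$ such
that the following holds for all $r$. Let $z$ be a random vector in $\R^r$
with
\[
 \E e^{\ii\ip{\xi}{z}}
 =\exp\!\left(-\tfrac12\xi\tr\Sigma\xi+\ii\varphi(\xi)+\Delta(\xi)\right)
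 \qquad(\norm{\xi}_\infty\le Cr^{1/4}).
\]
Assume that $\Sigma$ is positive semidefinite with diagonal entries at most
$v$, that $\varphi$ is a real cubic form whose coefficients have absolute
values summing to at most $\varepsilon$, and that $|\Delta|\le\varepsilon$.
Then
\[
 \Pp(\norm{z}_\infty\le1/2)\ge\beta^r/4.
\]
\end{lemma}

\begin{proof}
Let $\Xi_0$ have density proportional to $u^{-6}\sin^6(u/12)$. Its
characteristic function $h_0$ is a multiple of the sixfold convolution of
$\1_{[-1/12,1/12]}$. Hence $h_0\ge0$, and $h_0(x)=0$ for $|x|\ge1/2$. Put
\[
 m_4=1+\E\Xi_0^4<\infty,\qquad \beta=\E e^{-v\Xi_0^2/2},\qquad
 \varepsilon=\frac{\beta}{6m_4},\qquad C=\Bigl(\frac{16m_4}{\beta}\Bigr)^{1/4}.
\]
Let $\Xi$ equal $\Xi_0$ when $|\Xi_0|\le Cr^{1/4}$ and $0$ otherwise, and
set $h(x)=\E\cos(\Xi x)$. Then $h_0\le h\le h_0+2\Pp(|\Xi_0|>Cr^{1/4})$.
By Markov's inequality,
\begin{equation}\label{eq:h}
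 0\le h\le1,\qquad h(x)\le\frac{\beta}{8r}\quad(|x|\ge1/2).
\end{equation}

Let $\xi$ have independent coordinates distributed as $\Xi$, and let $g$ be
a centered Gaussian vector with covariance $\Sigma$. For $J\subseteq[r]$,
obtain $\xi_J$ from $\xi$ by setting the coordinates outside $J$ to zero,
and define
\[
 G_J=\E\exp(-\tfrac12\xi_J\tr\Sigma\xi_J)=\E\prod_{i\in J}h(g_i),
 \qquad G=G_{[r]}.
\]
For $j\notin J$ and $u\in\R$, we claim that
\begin{equation}\label{eq:sandwich}
 e^{-vu^2/2}G_J\le
 \E\exp\!\left(-\tfrac12(\xi_J+u\ee_j)\tr\Sigma(\xi_J+u\ee_j)\right)\le G_J.
\end{equation}
Since $\xi_J$ is symmetric, the exponential of the cross term may be
replaced by $\cosh(u\ee_j\tr\Sigma\xi_J)\ge1$, which gives the lower bound.
The middle expression also equals $\E[e^{\ii ug_j}\prod_{i\in J}h(g_i)]$,
and $h\ge0$ gives the upper bound.

Averaging \eqref{eq:sandwich} over $u=\xi_j$ yields
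$G_{J\cup\{j\}}\ge\beta G_J$. In particular $G\ge\beta^r$, and
\[
 \E\bigl[|\xi_j|^3e^{-\xi\tr\Sigma\xi/2}\bigr]
 \le m_4G_{[r]\setminus\{j\}}\le m_4G/\beta.
\]
We have $3|\xi_a\xi_b\xi_c|\le|\xi_a|^3+|\xi_b|^3+|\xi_c|^3$ and
$|e^{\ii\varphi+\Delta}-1|\le|\varphi|+2\varepsilon$. Therefore
\[
 \E\prod_ih(z_i)
 =\E\bigl[e^{-\xi\tr\Sigma\xi/2}e^{\ii\varphi(\xi)+\Delta(\xi)}\bigr]
 \ge\Bigl(1-2\varepsilon-\frac{\varepsilon m_4}\beta\Bigr)G\ge\frac G2.
\]
The same Fourier representation gives
$\E\prod_{i\ne j}h(z_i)\le e^\varepsilon G_{[r]\setminus\{j\}}\le2G/\beta$
for each $j$. Finally, \eqref{eq:h} implies
\[
 \1_{\{\norm z_\infty\le1/2\}}\ge
 \prod_ih(z_i)-\frac\beta{8r}\sum_j\prod_{i\ne j}h(z_i).
\]
The expectation of the right side is at least $G/2-G/4\ge\beta^r/4$.
\end{proof}

The next lemma strengthens the positivity of moments to a positivity of
cumulants, after decomposing the limiting law as a mixture.

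\begin{lemma}\label{lem:limit}
Let $L_n\to\infty$, and let $\ZZ_n$ be an $r$-tuple of real Gram kernels on
a finite nonempty set $X_n$. Suppose that
$\sup_n\E\norm{\ZZ_n}_\infty^q<\infty$ for every $q\ge1$. Suppose also that
each coordinate of $\ZZ_n$ has mean at least $-1/4$ on $V\times V'$ whenever
$|V|,|V'|\ge|X_n|/L_n$. Then there is a random probability measure $\nu$ on
$\R^r$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Along a subsequence, $\ZZ_n$ converges in distribution, and in all
moments, to the mixture $\E\nu$.
\item Almost surely, $\nu$ has finite moments of all orders, and each
coordinate of its mean is at least $-1/4$.
\item For all nonzero $\alpha_1,\ldots,\alpha_m$, the product
$\kappa_{\alpha_1}(\nu)\cdots\kappa_{\alpha_m}(\nu)$ is integrable and has
nonnegative expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[x]_n$ for the point of $[-n,n]$ nearest to $x$. Pass to a
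subsequence on which $L_n$ grows fast enough. Lemma~\ref{lem:regularity}(i),
with $\varepsilon=e^{-n}$ and the functions $n^{-1}[\ZZ_n^\alpha]_n$ for
$|\alpha|\le n$, then gives a partition of $X_n$ into at most $\sqrt{L_n}$
parts. Let $(V,V')$ be its random cell, and let $\nu_n$ be the law of
$\ZZ_n$ on $V\times V'$. Thus $\E\nu_n$ is the law of $\ZZ_n$. By Jensen's
and H\"older's inequalities, each moment and each cumulant of $\nu_n$ is
bounded in every $L^p$ with $p<\infty$, uniformly in $n$.

Fix $\alpha\ne0$, and put $q=|\alpha|$ and $\omega=e^{2\pi\ii/q}$. Given
the cell, choose independent uniform $x_1,\ldots,x_q\in V$ and
$y_1,\ldots,y_q\in V'$, and define
\[
 \widetilde\kappa_\alpha(V,V')
 =q^{-2}\,\E\Bigl[\Bigl(\sum_{a,b}\omega^{a-b}\ZZ_n(x_a,y_b)\Bigr)^\alpha
 \Bigm|V,V'\Bigr].
\]
If a coordinate of $\ZZ_n$ is $\ip{\sigma(x)}{\sigma(y)}$, then the
corresponding coordinate of the inner sum is
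\[
 \Bigl\langle\sum_a\omega^a\sigma(x_a),\ \sum_b\omega^b\sigma(y_b)\Bigr\rangle
\]
in the complexified Hilbert space. This is a Gram kernel on $X_n^q$. By
taking products and applying \eqref{eq:gram}, we see that
$\widetilde\kappa_\alpha$ is a Gram kernel on the set of parts. Since $V$
and $V'$ are independent and identically distributed,
\begin{equation}\label{eq:exact}
 \E\prod_{j=1}^m\widetilde\kappa_{\alpha_j}(V,V')\ge0.
\end{equation}

We next compare $\widetilde\kappa_\alpha$ with $\kappa_\alpha(\nu_n)$.
Expansion writes $\widetilde\kappa_\alpha$ as a fixed linear combination of
terms
\begin{equation}\label{eq:term}
 \E\Bigl[\prod_{a,b}\ZZ_n(x_a,y_b)^{\beta_{ab}}\Bigm|V,V'\Bigr].
\end{equation}
By Lemma~\ref{lem:good}, replacing each term by
$\prod_{a,b}\mu_{\beta_{ab}}(\nu_n)$ turns the combination into
$\kappa_\alpha(\nu_n)$. Each pair $(x_a,y_b)$ is unconditionally uniform on
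$X_n\times X_n$. The moment hypothesis and H\"older's inequality therefore
show that truncating the monomials at level $n$ changes both
\eqref{eq:term} and its replacement by $o(1)$ in $L^1$. After truncation
they differ by at most $4q^2n^{q^2}e^{-n}$ on regular cells, by
Lemma~\ref{lem:regularity}(ii). They differ by at most $2n^{q^2}$ on the
other cells, which have probability at most $e^{-n}$. Hence
$\widetilde\kappa_\alpha-\kappa_\alpha(\nu_n)\to0$ in $L^1$. Both variables
are bounded in every $L^p$ with $p<\infty$, so \eqref{eq:exact} gives
\begin{equation}\label{eq:approx}
 \liminf_n\E\prod_{j=1}^m\kappa_{\alpha_j}(\nu_n)\ge0.
\end{equation}

The random measures $\nu_n$, together with their sequences of moments, form
a tight family. By the theorems of Prokhorov and Skorokhod, we may pass to
a subsequence and assume that, almost surely, $\nu_n$ converges weakly to
some $\nu$ and all its moments converge. Convergence of the higher moments
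gives uniform integrability, so the limits are the moments of $\nu$. The
$L^p$ bounds allow us to pass to the limit in expectations. This proves
(a), and (c) follows from \eqref{eq:approx}. Parts with fewer than
$|X_n|/L_n$ points cover at most an $L_n^{-1/2}$ proportion of $X_n$. The
hypothesis on means thus applies to the random cell with probability
tending to one, which proves (b).
\end{proof}

\begin{theorem}\label{thm:correlation}
For every $D\ge1$ there is $A\ge4$ such that the following holds. Let
$r\ge2$, put $S=Ar$, and let $L$ be sufficiently large in terms of $D$ and
$r$. Let $Z_1,\ldots,Z_r$ be real Gram kernels on a finite nonempty set $X$
satisfying these conditions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|Z_i|\le L^3$ for every $i$.
\item For every nonempty $J\subseteq[r]$ and $0\le\lambda\le L$,
\[
 \Pp\Bigl(\sum_{i\in J}Z_i\ge DS|J|+\lambda\Bigr)\le e^{-2S\lambda}.
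\]
\item Each $Z_i$ has mean at least $-1/4$ on $V\times V'$ whenever
$V,V'\subseteq X$ have at least $|X|/L$ elements each.
\end{enumerate}
Then
\[
 \Pp(Z_i\ge-1\text{ for every }i)\ge e^{-S}.
\]
\end{theorem}

\begin{proof}
Take $\beta,\varepsilon,C$ from Lemma~\ref{lem:box} with $v=6D$, and choose
$A$ so that
\begin{equation}\label{eq:A}
 A\ge8C,\qquad \frac{96D}{A}\le\varepsilon,\qquad
 \frac{6144DC^4}{A^2}\le\varepsilon,\qquad A>\log\frac{16}\beta.
\end{equation}
Fix $r$, and suppose that there are counterexamples $\ZZ_n$ with
$L_n\to\infty$. By (i) and (ii), the moments of $(Z_i)_+$ are bounded along
the sequence, since values above $DS+L_n$ contribute at most
$L_n^{3q}e^{-2SL_n}$ to the $q$th moment. For odd $q$, \eqref{eq:gram}
gives $\E Z_i^q\ge0$, that is, $\E(Z_i)_-^q\le\E(Z_i)_+^q$. All absolute
moments are therefore bounded, and Lemma~\ref{lem:limit} provides a random
measure $\nu$. Let $z$ have law $\E\nu$.

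\smallskip\noindent\emph{Step 1: a bound for products of cumulants.}
Fix a nonempty $J\subseteq[r]$ and put $z_J=\sum_{i\in J}z_i$. By (ii),
$\Pp(z_J>DS|J|+\lambda)\le e^{-2S\lambda}$ for all $\lambda\ge0$. Hence
$\E e^{S(z_J)_+}\le2e^{DS^2|J|}$. The odd moments of $z_J$ are nonnegative,
so $\E\sinh(S(z_J)_-)\le\E\sinh(S(z_J)_+)<\infty$. We may thus sum the
moment series, obtaining
\[
 \sum_{q\ge0}\frac{\E(Sz_J)^q}{q!}=\E e^{Sz_J}\le e^{2DS^2|J|}.
\]
Define the random variables $a_\alpha=\kappa_\alpha(\nu)S^{|\alpha|}/\alpha!$.
Comparing terms of each total degree in \eqref{eq:cumulants} gives
\begin{equation}\label{eq:master}
 \sum_{m\ge0}\frac1{m!}\sum_{\alpha_1,\ldots,\alpha_m}
 \E(a_{\alpha_1}\cdots a_{\alpha_m})\le e^{2DS^2|J|},
\end{equation}
where the $\alpha_j$ range over nonzero multi-indices supported on $J$.
Every term on the left is nonnegative by Lemma~\ref{lem:limit}(c).

Put $Q=2DrS^2\ge r^3$, and fix an even integer $m\in[Q,2Q]$. For any
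finitely many complex numbers $\zeta_\alpha$ of modulus at most one,
expansion and \eqref{eq:master} with $J=[r]$ yield
\begin{equation}\label{eq:moment}
 \E\Bigl|\sum_\alpha\zeta_\alpha a_\alpha\Bigr|^m\le m!\,e^Q\le(6Q)^m.
\end{equation}

\smallskip\noindent\emph{Step 2: cumulants of orders two and three.}
Let $\Sigma$ be the covariance matrix of $\nu$. Then
$a_{2\ee_j}=S^2\Sigma_{jj}/2\ge0$, and \eqref{eq:master} with $J=\{j\}$
gives $\E e^{S^2\Sigma_{jj}/2}\le e^{2DS^2}$. Consequently
$\Pp(\Sigma_{jj}>6D)\le e^{-DS^2}\le1/(4r)$. With probability at least
$3/4$,
\begin{equation}\label{eq:second}
 \max_j\Sigma_{jj}\le6D.
\end{equation}

There are at most $r^3\le m$ multi-indices of order three. Summing
\eqref{eq:moment} over all choices of signs $\zeta_\alpha=\pm1$ for them
gives $\E(\sum_{|\alpha|=3}|a_\alpha|)^m\le(12Q)^m$. By Markov's inequality,
with probability at least $3/4$,
\begin{equation}\label{eq:third}
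 \sum_{|\alpha|=3}\frac{|\kappa_\alpha(\nu)|}{\alpha!}
 \le\frac{48Q}{S^3}=\frac{96D}A\le\varepsilon.
\end{equation}

\smallskip\noindent\emph{Step 3: cumulants of higher order.}
For $d\ge1$, put $\psi_d(\zeta)=\sum_{|\alpha|=d}a_\alpha\zeta^\alpha$, and
let $H_d$ be the maximum of $|\psi_d(\zeta)|$ over complex $\zeta$ with
$\norm\zeta_\infty\le1/2$. The Poisson kernel of the unit disc is at most
$3$ at points of modulus at most $1/2$. The Poisson formula in each variable
and Jensen's inequality show that $H_d^m$ is at most $3^r$ times the mean of
$|\psi_d|^m$ on the torus $|\zeta_1|=\cdots=|\zeta_r|=1$. Thus
\eqref{eq:moment} gives $\E H_d\le3^{r/m}\cdot6Q\le18Q$. With probability
at least $3/4$, we therefore have
\begin{equation}\label{eq:higher}
 \sum_{d\ge4}2^{-d}H_d\le12Q.
\end{equation}
When \eqref{eq:higher} holds, homogeneity shows that, for complex $s$ with
$\norm s_\infty\le S/4$,
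\begin{equation}\label{eq:remainder}
 \sum_{d\ge4}|\psi_d(s/S)|\le12Q\left(\frac{4\norm s_\infty}S\right)^4.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
With probability at least $1/4$, all of \eqref{eq:second},
\eqref{eq:third}, and \eqref{eq:higher} hold. Fix such a $\nu$ that also
satisfies Lemma~\ref{lem:limit}(b), and let $\bar z$ be its mean.

Let $\xi\in\R^r$ satisfy $\norm\xi_\infty\le Cr^{1/4}$. Since $A\ge8C$,
\eqref{eq:remainder} shows that the power series $\sum_d\psi_d(w\xi/S)$ in
$w$ converges for $|w|\le2$. By \eqref{eq:cumulants}, the Taylor series of
its exponential is the moment series of $\ip\xi z$ under $\nu$. That series
therefore has radius of convergence at least $2$, and it represents
$\int e^{w\ip\xi z}\,d\nu$ for $|w|<2$. Taking $w=\ii$, we get
\[
 \int e^{\ii\ip{\xi}{z-\bar z}}\,d\nu
 =\exp\Bigl(-\tfrac12\xi\tr\Sigma\xi
 -\ii\sum_{|\alpha|=3}\kappa_\alpha(\nu)\frac{\xi^\alpha}{\alpha!}
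 +\Delta(\xi)\Bigr),
\]
where \eqref{eq:remainder} and \eqref{eq:A} give
\[
 |\Delta(\xi)|\le12Q\,\frac{256C^4r}{S^4}=\frac{6144DC^4}{A^2}\le\varepsilon.
\]
Lemma~\ref{lem:box} now gives $\nu(\norm{z-\bar z}_\infty\le1/2)\ge\beta^r/4$.
Since every coordinate of $\bar z$ is at least $-1/4$, this box is contained
in the open set $\mathcal O=(-1,\infty)^r$. Along the convergent
subsequence,
\[
 \liminf_n\Pp(\ZZ_n\in\mathcal O)\ge\E\nu(\mathcal O)\ge\beta^r/16>e^{-Ar}.
\]
This contradicts the choice of the $\ZZ_n$.
\end{proof}

The order of the exponent $S$ cannot be reduced. Take $X=(\{-1,1\}^n)^r$,
$Z_i(x,y)=\ip{x_i}{y_i}/\sqrt n$, and $L=n^{1/6}$. Condition (i) is
immediate, and (ii) follows from Hoeffding's inequality. By Bessel's
inequality, the means in (iii) are at least $-L/\sqrt n$. On the other hand,
as $n\to\infty$ the probability that every $Z_i\ge-1$ tends to
$\Pp(g\ge-1)^r$, where $g$ is a standard Gaussian variable.

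\section{Monochromatic books}\label{sec:book}

As in \cite{YM}, only the colors in a set $I$ receive pages. For the other
colors we ask merely for a clique.

\begin{lemma}\label{lem:book}
Let $D\ge1$, let $A$ be given by Theorem~\ref{thm:correlation}, let $r\ge2$,
and put $S=Ar$. Suppose that $p,\eta,\theta\in(0,1)$ satisfy
\begin{equation}\label{eq:lambda}
 \lambda_0:=\frac3{2\eta}\log\frac ep\le DS-2,
\end{equation}
and let $K$ be sufficiently large in terms of $D,r,p,\eta,\theta$. Let
$I\subseteq[r]$, and let $t_1,\ldots,t_r$ be positive integers with
$\theta K\le t_i\le K$ for $i\in I$. In an $r$-edge-colored complete graph,
let $X$ and $Y_i$, for $i\in I$, be nonempty vertex sets such that
\[
 p_i:=p_i(X,Y_i)\ge p\quad(i\in I),\qquad
 |X|\ge\exp\Bigl(16S\sum_{i=1}^rt_i\Bigr).
\]
Then one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For some $i\notin I$, the set $X$ contains a color-$i$ clique on $t_i$
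vertices.
\item For some $i\in I$, there is a color-$i$ book $(T,P)$ with
$T\subseteq X$, $|T|=t_i$, $P\subseteq Y_i$, and
\[
 |P|\ge p_i^{t_i}e^{-4\eta t_i}|Y_i|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, implicit constants may depend on $D,r,p,\eta,\theta$. For
$i\in I$, put $q_i=p_ie^{-\eta}\ge p/e$.

A \emph{configuration} consists of a nonempty reservoir $X'\subseteq X$,
color-$i$ cliques $T_i\subseteq X$ of sizes $s_i\le t_i$ for $i\in[r]$, and
nonempty pages $Y_i'\subseteq Y_i$ for $i\in I$. We require that
$X'\subseteq N_i(x)$ for all $i$ and all $x\in T_i$. For $i\in I$, we also
require that $Y_i'\subseteq N_i(x)$ for all $x\in T_i$, and that
$d_i:=p_i(X',Y_i')>q_i$. For $i\in I$, define the \emph{surplus} and
\emph{cost}
\begin{equation}\label{eq:cost}
 u_i=\frac{d_i}{q_i}-1,\qquad
 c_i=\frac1\eta\left(\log\frac{q_i^{s_i}|Y_i|}{|Y_i'|}\right)_+
 +\frac{\eta t_i}{u_i}.
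\end{equation}
The configuration is \emph{admissible} if $c_i\le t_i+2s_i$ for all
$i\in I$. Its \emph{score} is
\[
 \Phi=\log|X'|-4S\sum_{i\in I}c_i+11S\sum_{i=1}^rs_i.
\]
Shrinking $X'$ alone never increases a cost.

The initial configuration, with $X'=X$, $Y_i'=Y_i$, and empty spines, is
admissible because $u_i=e^\eta-1\ge\eta$. If some admissible configuration
has $s_i=t_i$, we are done. Indeed, (a) holds when $i\notin I$. When
$i\in I$, the inequality $c_i\le3t_i$ gives
$|Y_i'|\ge q_i^{t_i}e^{-3\eta t_i}|Y_i|$, which is (b).

Suppose that this never happens, and fix an admissible configuration of
maximum score. Comparison with the initial configuration gives
\begin{equation}\label{eq:reservoir}
 \log|X'|\ge(16-4-11)S\sum_it_i\ge2S.
\end{equation}
Moreover $\eta/3\le u_i\le e/p$ for $i\in I$. We shall find an admissible
configuration of larger score.

\smallskip\noindent\emph{The kernels.}
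For $i\in I$ and $x\in X'$, choose $\Gamma_i(x)\subseteq N_i(x)\cap Y_i'$ of
size exactly $d_i|Y_i'|$. Let $f_{i,x}=d_i^{-1}\1_{\Gamma_i(x)}-1$, a
function of mean zero on $Y_i'$. Define the Gram kernel
\[
 Z_i(x,x')=\Lambda_i\,\E_{y\in Y_i'}\bigl[f_{i,x}(y)f_{i,x'}(y)\bigr],
 \qquad \Lambda_i=\frac{\eta t_i(1+u_i)}{u_i^2}=\Theta(K).
\]
Equivalently,
\begin{equation}\label{eq:density}
 \frac{|\Gamma_i(x)\cap\Gamma_i(x')|}{|\Gamma_i(x)|}
 =d_i\left(1+\frac{Z_i(x,x')}{\Lambda_i}\right).
\end{equation}
For $i\notin I$, put $Z_i=0$. Let $L=\sqrt K$.

Suppose that $d_i$ is replaced by a number at least $d_i(1+z/\Lambda_i)$,
where $|z|\le3L$. The new surplus is at least $u_i(1+u_iz/(\eta t_i))$, and
$|u_iz/(\eta t_i)|\le1/2$ for large $K$. So the surplus stays positive, and
\begin{equation}\label{eq:change}
 \text{the term $\eta t_i/u_i$ }
 \begin{cases}
  \text{decreases by at least }2z/3,&\text{if }z\ge0,\\
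  \text{increases by at most }2,&\text{if }z=-1.
 \end{cases}
\end{equation}
We now check the hypotheses of Theorem~\ref{thm:correlation} on $X'$.
Condition (i) holds because $|Z_i|\le\Lambda_i/d_i=O(K)$ for $i\in I$.

\smallskip\noindent\emph{Condition \textup{(ii)}.}
Fix $x\in X'$ and a nonempty $J\subseteq[r]$. For $x'\in X'$ and $i\in J$,
put
\[
 n_i(x')=\bigl\lfloor(\min\{Z_i(x,x'),3L\}-\lambda_0)_+\bigr\rfloor.
\]
Let $X_{\mathbf n}$ be a nonempty class of vertices $x'$ sharing one vector
$\mathbf n=(n_i)_{i\in J}$. Replace $X'$ by $X_{\mathbf n}$, and replace
$Y_i'$ by $\Gamma_i(x)$ for each $i$ with $n_i\ge1$. Every such $i$ lies in
$I$. The first term of its cost increases by at most
$\eta^{-1}\log(1/d_i)\le2\lambda_0/3$. By \eqref{eq:density} and
\eqref{eq:change}, the second term decreases by at least
$2(n_i+\lambda_0)/3$. The new configuration is therefore admissible, and
maximality gives
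\[
 |X_{\mathbf n}|\le|X'|\exp\Bigl(-\frac{8S}3\sum_{i\in J}n_i\Bigr).
\]
Summing over $\mathbf n$, we obtain, for uniform $x'\in X'$,
\[
 \E\exp\Bigl(2S\sum_{i\in J}n_i(x')\Bigr)
 \le(1-e^{-2S/3})^{-|J|}\le2^{|J|}.
\]
Hence $\Pp(\sum_{i\in J}n_i(x')\ge|J|+\lambda)\le e^{-2S\lambda}$ for all
$\lambda\ge0$.

Now let $0\le\lambda\le L$, and suppose that
$\sum_{i\in J}Z_i(x,x')\ge DS|J|+\lambda$. If some $Z_i(x,x')$ with $i\in J$
exceeds $3L$, then $n_i(x')\ge3L-\lambda_0-1\ge r+L$. Otherwise
$n_i(x')\ge Z_i(x,x')-\lambda_0-1$ for all $i\in J$, and we use
\eqref{eq:lambda}. In both cases $\sum_{i\in J}n_i(x')\ge|J|+\lambda$.
Averaging over $x$ proves (ii).

\smallskip\noindent\emph{Condition \textup{(iii)}.}
We may assume that $i\in I$. Put $\delta=K^{-2/3}$. For $V\subseteq X'$ with
$|V|\ge|X'|/L$, let $g_V=\E_{x\in V}f_{i,x}$. This function on $Y_i'$ has
mean zero and takes values in $[-1,1/d_i]$. We claim that
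\begin{equation}\label{eq:high}
 H:=\{y\in Y_i':g_V(y)>\delta\}\quad\text{satisfies}\quad|H|\le K^{-2}|Y_i'|.
\end{equation}
Suppose not. The ratio $|\Gamma_i(x)\cap H|/(d_i|H|)$ is at most $1/d_i$,
and its mean over $x\in V$ exceeds $1+\delta$. It is therefore at least
$1+\delta/2$ on a set $V_1\subseteq V$ with $|V_1|\ge d_i\delta|V|/2$.
Replace $X'$ by $V_1$ and $Y_i'$ by $H$. By \eqref{eq:change} with
$z=\Lambda_i\delta/2=\Theta(K^{1/3})$, the cost $c_i$ falls by
$\Omega(K^{1/3})-O(\log K)$. The other costs do not rise, and $\log|X'|$
falls by only $O(\log K)$. This contradicts maximality and proves
\eqref{eq:high}.

It follows that $\E(g_V)_-=\E(g_V)_+\le\delta+K^{-2}/d_i\le2\delta$. If
$V'\subseteq X'$ also has at least $|X'|/L$ elements, then \eqref{eq:high}
gives
\[
 \E\bigl[(g_V)_+(g_{V'})_-\bigr]\le\delta\,\E(g_{V'})_-+K^{-2}/d_i\le3\delta^2.
\]
The same holds with $V$ and $V'$ exchanged. The mean of $Z_i$ on
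$V\times V'$ is thus
\[
 \Lambda_i\,\E[g_Vg_{V'}]\ge-6\Lambda_i\delta^2=-O(K^{-1/3})\ge-1/4.
\]

\smallskip\noindent\emph{Extending a spine.}
By Theorem~\ref{thm:correlation}, some $x\in X'$ has at least $e^{-S}|X'|$
partners $x'\in X'$ with $Z_i(x,x')\ge-1$ for all $i$. For some color $j$,
the set $X''$ of partners lying in $N_j(x)$ satisfies
\[
 |X''|\ge\frac{e^{-S}|X'|-1}r\ge e^{-2S}|X'|,
\]
by \eqref{eq:reservoir}. Add $x$ to $T_j$ and replace $X'$ by $X''$. If
$j\in I$, also replace $Y_j'$ by $\Gamma_j(x)$. In that case the first term
of $c_j$ does not increase, because $s_j$ grows by one and the page shrinks
by the factor $d_j>q_j$. The second term increases by at most $2$, by
\eqref{eq:density} and \eqref{eq:change}. No other cost increases. The
result is an admissible configuration whose score has grown by at least
$-2S-8S+11S>0$, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

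Set $D=50000$, take the corresponding absolute constant $A$ from
Theorem~\ref{thm:correlation}, and let $r_0=2000A$. For $r\ge r_0$, put
\[
 S=Ar,\qquad \theta=\frac{\log r}{320S},\qquad
 \eta=\frac\theta{32},\qquad \gamma=\frac\theta8,\qquad p=\frac\theta{2r}.
\]
Then $e/p=640eAr^2/\log r\le r^3$, so
\[
 \frac3{2\eta}\log\frac ep\le46080S\le DS-2.
\]
Thus these parameters satisfy \eqref{eq:lambda}.

\begin{proof}[Proof of Theorem~\ref{thm:offdiag}]
Fix $r\ge r_0$, and let $K$ be large. We show that, for
$\bb\in\{0,\ldots,K\}^r$, every $\bb$-bounded set $W$ satisfies
\begin{equation}\label{eq:claim}
 |W|\le\M(\bb)\exp\bigl(-\gamma(B-rK/2)_+\bigr).
\end{equation}
This gives the theorem with $c_0=1/(2560A)$.

Take a counterexample with $B$ minimal, and write $N=|W|$. Since $W$ is
nonempty, every $b_i\ge1$. By \eqref{eq:ES} we have $B>rK/2$, so
$w_i=b_i/B\le2/r\le1/3$. Lemma~\ref{lem:multinomial} gives
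\begin{equation}\label{eq:N}
 \log N\ge\frac{rK}2\Bigl(\log\frac r{2e}-\gamma\Bigr)\ge\frac13rK\log r.
\end{equation}
If $(T,P)$ is a color-$i$ book in $W$ with $1\le|T|=t\le b_i$, then $P$ is
$(\bb-t\ee_i)$-bounded. The minimality of $B$ and the failure of
\eqref{eq:claim} for $W$ imply
\begin{equation}\label{eq:page}
 |P|<e^{\gamma t}\,\frac{\M(\bb-t\ee_i)}{\M(\bb)}\,N.
\end{equation}

For $v\in W$, let $d_i(v)=|N_i(v)\cap W|/N$. The case $t=1$ of
\eqref{eq:page} gives $d_i(v)\le e^\gamma w_i$. Since
$\sum_id_i(v)=1-1/N$ and $\sum_iw_i=1$,
\[
 \sum_i(w_i-d_i(v))_+=\sum_i(d_i(v)-w_i)_++\frac1N\le2\gamma+\frac1N.
\]
Classify the vertices of $W$ by the vector
$(\lfloor Kd_i(v)\rfloor)_{i\in[r]}$, and let $X$ be a largest class. There
are at most $K^r$ classes, so \eqref{eq:N} gives
\begin{equation}\label{eq:X}
 \log|X|\ge\tfrac14rK\log r.
\end{equation}
Put $p_i=p_i(X,W)$ and $h_i=(1-p_i/w_i)_+$. For any fixed $v\in X$, we have
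$p_i\ge d_i(v)-1/K$ for all $i$. Hence
\begin{equation}\label{eq:deficit}
 \sum_ib_ih_i=B\sum_i(w_i-p_i)_+
 \le B\Bigl(2\gamma+\frac1N+\frac rK\Bigr)\le3\gamma rK.
\end{equation}

Define
\[
 \tau_i=\lceil\theta K+8b_ih_i\rceil,\qquad I=\{i:\tau_i\le b_i\},\qquad
 t_i=\min\{\tau_i,b_i+1\}.
\]
By \eqref{eq:deficit}, $\sum_it_i\le\theta rK+24\gamma rK+r\le5\theta rK$.
With \eqref{eq:X}, this gives
\[
 16S\sum_it_i\le80S\theta rK=\tfrac14rK\log r\le\log|X|.
\]
For $i\in I$, we have $\theta K\le t_i=\tau_i\le b_i\le K$ and $h_i\le1/8$.
Therefore $p_i\ge\frac78w_i\ge\frac78\theta/r\ge p$.

Apply Lemma~\ref{lem:book} with $Y_i=W$ for all $i\in I$. Outcome (a) is
impossible, because $t_i=b_i+1$ for $i\notin I$ and $W$ is $\bb$-bounded.
So for some $i\in I$ there is a color-$i$ book in $W$ whose spine has $t_i$
vertices. Since $p_i\ge w_i(1-h_i)\ge w_ie^{-2h_i}$, its page satisfies
\[
 |P|\ge w_i^{t_i}\exp\bigl(-(2h_i+4\eta)t_i\bigr)N.
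\]
On the other hand, \eqref{eq:page} and Lemma~\ref{lem:multinomial} give
\[
 |P|<w_i^{t_i}\exp\Bigl(\gamma t_i-\frac{t_i^2}{4b_i}\Bigr)N.
\]
Comparing the two bounds, we find
\[
 \frac{t_i}{4b_i}<2h_i+4\eta+\gamma=2h_i+\frac\theta4.
\]
This contradicts $t_i\ge\theta b_i+8b_ih_i$ and proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Stirling's formula, $M_r(k)=r^{rk}\exp(-O_r(\log k))$, where the implicit
constant depends on $r$. If $r\ge r_0$, apply Theorem~\ref{thm:offdiag} with
$b_1=\cdots=b_r=K=k-1$. For sufficiently large $k$ it gives
\[
 R_r(k)\le1+M_r(k)\exp\bigl(-\tfrac12c_0(k-1)\log r\bigr)
 \le\frac2{r!}M_r(k)\exp\bigl(-\tfrac13c_0k\log r\bigr).
\]
If $2\le r<r_0$, then \eqref{eq:balister} gives
$R_r(k)\le(2/r!)M_r(k)e^{-\delta_rk/2}$ for sufficiently large $k$. Let $c$
be the smallest of $c_0/3$ and the finitely many numbers
$\delta_r/(2\log r)$ with $2\le r<r_0$.
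\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
Combine Theorem~\ref{thm:main} with $(2/r!)M_r(k)\le r^{rk}$, and take
$k$th roots.
\end{proof}

\end{document}
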